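\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\sj}{\mathsf{j}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On the ODE/IM correspondence for all states of the Virasoro minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the local Hamiltonians of the Quantum KdV model on the state space of a Virasoro minimal model $M(a,b)$. We prove that their joint eigenvalues are in bijection with the $\Z_b$-symmetric rational potentials $U=O(w^{-2})$ for which $\psi''=(w^{b-2}-Ew^{a-2}+U)\psi$ has projectively trivial monodromy for every $E$. The eigenvalues are universal polynomials in the Laurent coefficients of $U$, and the multiplicities on the two sides agree.

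Consequently, these potentials are counted by the characters of the minimal model, and they are real if the model is unitary. This extends to all states the description of the primary states found by Dorey, Dunning, Gliozzi and Tateo.

Our approach rests on the analysis of the poles of the monster potentials that fall into the origin. It yields first the correspondence on every Verma module with $c<1$, and then a cancellation that mirrors the resolution of an irreducible module by Verma modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
According to the ODE/IM correspondence, the spectra of certain integrable quantum field theories are encoded by linear differential equations. The basic instance was conjectured by Dorey--Tateo \cite{DT} and Bazhanov--Lukyanov--Zamolodchikov \cite{BLZ04}. It attaches to each eigenstate of the Quantum KdV model an anharmonic oscillator with finitely many apparent singularities, called a \emph{monster potential}. Conti and Masoero \cite{CM1,CM2} treated the regime of degree $2\alpha>2$ and large momentum. They labelled by partitions the purely real solutions of the Bethe Ansatz and, up to a technical conjecture, the monster potentials, and they matched the two. The comparison with the Hamiltonians themselves was left open.

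The Ising model, the Lee--Yang model and the other minimal models lie far from that regime. Their coupling is rational and their momentum is resonant. Their state space is a small quotient of a sum of Verma modules, and the poles of the monster potentials fall into the origin. Dorey, Dunning, Gliozzi and Tateo \cite{DDGT} discovered that their \emph{primary} states are selected by one more condition, trivial monodromy at the origin. Feigin and Frenkel \cite[Conjecture 4]{FF11} proposed that a correspondence holds on irreducible modules at every level.

The main result of this paper is Theorem \ref{thm:main}, in which
\begin{itemize}
\item we prove that \emph{all} the states of a minimal model correspond to potentials with trivial monodromy everywhere;
\item we prove that every such potential arises, and we identify the multiplicities.
\end{itemize}

\subsection{Notation}
\begin{itemize}
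\item $g=\beta^2=\frac1{1+\alpha}\in(0,1)$ is the coupling and $x=2p\in\C$ is twice the momentum. We set
\[
c=13-6(g+g^{-1}),\qquad h=\frac{x^2}{4g}=\frac{P^2}{2},\qquad \Delta=h+\frac{c-1}{24}.
\]
\item $x_{r,s}=s-rg$, and $\Delta_{r,s}$ is the corresponding value of $\Delta$.
\item $D=z\frac{d}{dz}$ is the Euler operator.
\item $\mc P_N$ is the set of partitions of $N$. We write $\ell(\la)$ for the length of $\la$ and $\la'$ for its conjugate.
\item `Generic' means outside a proper analytic subset.
\end{itemize}

\subsection{Quantum KdV and the monster potentials}
The Quantum KdV Hamiltonians $I_{2k-1}$, $k\ge1$, are the commuting zero modes of Virasoro densities $T^k+\cdots$ \cite{BLZ96,FF96}. Their coefficients are polynomial in $c$, see \cite{Zhao}. The first two are
\[
I_1=L_0-\frac c{24},\qquad I_3=I_1^2-\frac{I_1}6+\frac{c}{1440}+2\sum_{n>0}L_{-n}L_n .
\]
They act on every highest weight module and commute with homomorphisms of modules. We denote by $V_N(\Delta)$ the level $N$ subspace of the Verma module.

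In the variable $z\propto t^{2\alpha+2}$, the oscillators of \cite{BLZ04} read
\begin{equation}\label{eq:ode}
D^2\psi=(u(z)-Ez^g)\psi,\qquad u=\frac{x^2}4+z-2D\Big(D-\frac g2\Big)\log\tau(z),
\end{equation}
with $\tau=\prod_{k=1}^N(z-z_k)$. One requires the nonzero $z_k$ to be \emph{apparent}: all solutions are meromorphic there, for all $E$. At infinity,
\begin{equation}\label{eq:laurent}
u=z+\sum_{i\ge0}u_{-i}z^{-i},\qquad u_0=g(h+N),\qquad u_{-i}=(2i+g)\sum_kz_k^i\quad(i\geq1).
\end{equation}
In Section \ref{sec:fam} we define a multiset $\mc S_N(x)$ of $|\mc P_N|$ such potentials, depending continuously on $(g,x)$. It contains all those with $\tau(0)\neq0$, together with their limits. Our first step is the following theorem.

\begin{theorem}\label{thm:verma}
For every $g\in(0,1)$ there are real polynomials $F_k(u_0,\dots,u_{1-k})$ such that, for all $x$ and $N$, the joint spectrum of the $I_{2k-1}$ on $V_N(\Delta)$, with algebraic multiplicities, is $\{(F_k(u))_{k\ge1}\,|\,u\in\mc S_N(x)\}$.

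Each $F_k$ is a nonzero multiple of $u_{1-k}$ plus a polynomial in the preceding variables, and
\[
F_1=\frac{u_0}g-\frac1{24},\qquad F_2=F_1^2-\frac{F_1}6+\frac c{1440}+\frac{4(1-g)}{g^2(2+g)}\,u_{-1}.
\]
\end{theorem}

\subsection{Minimal models and monodromy-free potentials}
Let $1<a<b$ be coprime and $g=a/b$. The \emph{Kac table} is the set of pairs $(r,s)$ with $0<r<b$ and $0<s<a$, modulo $(r,s)\sim(b-r,a-s)$. The chiral state space of $M(a,b)$ is the sum, over the Kac table, of the irreducible modules $L_{r,s}$ of highest weight $\Delta_{r,s}$.

\begin{definition}
$\mc M_{a,b}$ is the set of functions $U$ such that $w^2U(w)$ is a rational function of $w^b$, bounded at infinity, and such that for every $E\in\C$ the ratio of any two independent solutions of
\begin{equation}\label{eq:w}
\psi''(w)=\big(w^{b-2}-Ew^{a-2}+U(w)\big)\psi(w)
\end{equation}
is meromorphic on $\C$.
\end{definition}
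The substitution $z=w^b/b^2$, $u=z+b^{-2}(w^2U+\frac14)$ turns \eqref{eq:w} into the equation in \eqref{eq:ode}, after rescaling $E$ and $\psi$. We identify $U$ with $u$.

To define multiplicities, fix $x=x_{r,s}$ and add to $u$ a small generic polynomial vanishing at $0$. Consider the configurations of distinct nonzero apparent singularities of the perturbed problem. We let $\mult_{r,s}(U)$ be the number of those that tend to $U$ when the perturbation is removed.

\begin{theorem}\label{thm:main}
The map $U\mapsto(F_k(U))_{k\geq1}$ is a bijection from $\mc M_{a,b}$ onto the set of joint eigenvalues of the Quantum KdV Hamiltonians on $\bigoplus L_{r,s}$.

Each joint eigenvalue occurs in exactly one summand $L_{r,s}$. Its generalised eigenspace has dimension $\mult_{r,s}(U)$.
\end{theorem}

\begin{corollary}\label{cor:main}
(1) The monodromy-free potentials are counted by the characters of the minimal model:
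\[
\sum_{U\in\mc M_{a,b}}\mult_{r,s}(U)\,q^{F_1(U)+\frac c{24}}=\frac{\sum_{k\in\Z}\big(q^{\Delta_{r,s+2ak}}-q^{\Delta_{r,-s+2ak}}\big)}{\prod_{n\ge1}(1-q^n)}.
\]
(2) If $b=a+1$, every $U\in\mc M_{a,b}$ is real.
\end{corollary}
For example, the $\Z_5$-symmetric monodromy-free extensions of the cubic oscillator are counted by the two Rogers--Ramanujan products.

\subsection{Organisation of the paper}
In Section \ref{sec:fam} we place the monster potentials in a finite family and describe it at large momentum.

In Section \ref{sec:origin} we construct an involution on the potentials whose poles approach the origin. We deduce that $\mc M_{a,b}$ is an alternating sum of the multisets $\mc S_N(x)$.

In Section \ref{sec:heat} we construct heat invariants of the monster potentials, and we prove a residue formula.

In Section \ref{sec:kdv} we show that the Quantum KdV Hamiltonians have the same large momentum asymptotics as the heat invariants.

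In Section \ref{sec:proof} we prove that these asymptotics and the degenerations at the weights $\Delta_{r,s}$ determine the spectrum, and we conclude.

\subsection{Note on the literature}
The polynomial dependence of the eigenvalues on the poles was conjectured in \cite{BLZ04}. To our knowledge, it had been proved at all levels only for $c=-2$: by Masoero and Ruzza \cite{MR} for three Hamiltonians, and by Zhou \cite{Zhou} for all of them. Zhou also describes the resonant momenta at $c=-2$. That value has an empty Kac table, and both papers use explicit Laguerre Wronskians.

The appearance of Hermite Wronskians at large momentum is due to \cite{CM1}. We control it with Wilson's Calogero--Moser space \cite{Wi}, whose link with Oblomkov's potentials \cite{Ob} is explained in \cite{FHV}. Our Darboux transformations are a version of the reproduction procedure of \cite{MV}; see \cite{GM} for its relation to monodromy-free operators. The involution of Section \ref{sec:origin} pairs the same weights as the differentials of Felder's complex \cite{Fe}. The argument of Section \ref{sec:proof} is inspired by Zamolodchikov's recursion \cite{Za} and by the characterisation of shifted Schur functions through their zeros \cite{OO}.

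\section{Monster potentials in families}\label{sec:fam}

\subsection{Potentials on a disc}
\begin{definition}
Fix $R>0$. A \emph{potential} is a function
\[
u=\frac{x^2}4+v(z)-2D\Big(D-\frac g2\Big)\log\tau(z)
\]
of the following kind. The function $v$ is holomorphic for $|z|<R$, continuous for $|z|\le R$, and $v(0)=0$. The polynomial $\tau$ is monic with roots in $|z|<R$, and its nonzero roots are apparent for $D^2\psi=(u-Ez^g)\psi$.

If $\tau=z^n\tau_1$ with $\tau_1(0)\ne0$, then $u$ is also given by $(x',\tau_1)$, where $x'^2=x^2+4gn$. We call $x'$, with a choice of sign, the \emph{exponent} of $u$. We call $u$ \emph{simple} if $\tau_1$ has simple roots.
\end{definition}

In the coordinate $\xi=\frac2gz^{g/2}$ the equation is a Schr\"odinger equation with potential $V=z^{-g}(u-g^2/16)$. By \cite{DG}, a pole $\xi_0$ is apparent if and only if $V\sim m(m+1)(\xi-\xi_0)^{-2}$ with $m$ a positive integer, and the Laurent coefficients of orders $-1,1,\dots,2m-1$ vanish. We call $m$ the \emph{type} of the pole. It follows that a meromorphic function which is regular at $0$ and has only apparent poles is a potential. For distinct nonzero roots the conditions are the BLZ system
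\begin{equation}\label{eq:blz}
\Phi_k:=(D-g)v(z_k)+\sum_{j\ne k}\varphi(z_k/z_j)-g^2\Delta=0,
\end{equation}
where $\varphi=-2D(D-\frac g2)(D-g)\log(1-z)$. Note that $\varphi(0)=0$ and $\varphi(\infty)=-g^2$. We set $\Jac=\det(z_j\,\partial\Phi_k/\partial z_j)$.

We compare potentials on the circle $|z|=R$. The Fourier coefficients of $u$ there give $v$, the number $x^2/4+g\deg\tau$, and the power sums of the roots. Hence, if potentials and their exponents converge, so do $v$ and $\tau$. Conversely, if $x,v,\tau$ converge, the limit is a potential, because trivial monodromy is a closed condition.

\subsection{Darboux transformations}
Let $u$ have exponent $x$. A \emph{seed} is a solution $\psi=z^{x/2}(1+O(z))$ at $E=0$, with $z^{-x/2}\psi$ meromorphic. It exists and is unique if $x\notin\Z$. With $f=D\log\psi$, put
\[
\mc Du=(f+g/2)^2-Df .
\]
The operator $z^{-g/2}(D-f)$ maps solutions for $u$ to solutions for $\mc Du$. Thus $\mc Du$ is a potential of exponent $x+g$. We always choose $R$ so that the finitely many seeds in use have no zeros on the circle.

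The same construction with a solution of exponent $-x/2$ gives a potential $\mc D^{-1}u$ of exponent $x-g$. The solution $z^{-g/2}/\psi$ leads back from $\mc Du$ to $u$. If $x\notin\Z$, the seeds are the two Floquet solutions on the circle, so $\mc D^{\pm1}$ depend holomorphically on the restriction of $u$ to it.

\begin{lemma}\label{lem:collapse}
Let potentials $u_i$ with exponents $x_i\to x$ converge to $u$, and let $n$ roots tend to $0$. Then $u$ has an exponent $x'=x+2m$, with $m\in\Z$ and $m(m+x)=gn$. Moreover:\\
(1) If $g$ is irrational and $n>0$, then $\pm(x,x')=(x_{r,s},x_{r,-s})$ and $n=rs$, for some $r,s\ge1$.\\
(2) Let $g=a/b$, $0<r<b$, $x=x_{r,\sigma}$ and $x'=x_{r,\sigma'}$, with $\sigma,\sigma'$ integers. If $0<\sigma'<a$, then $\sigma=\sigma'$ and $n=0$.
\end{lemma}
\begin{proof}
The trace of the monodromy at $E=0$ is $2\cos\pi x=2\cos\pi x'$. This gives the first claim. We have $\mc D^ju_i\to\mc D^ju$ for positive and negative $j$, up to and including the first $j$ with $x+jg\in\Z$. The number of roots that tend to $0$ is then
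\[
\frac{(x'+jg)^2-(x+jg)^2}{4g}=n+jm\ \ge0 .
\]
(1) Since $m\neq0$, some $x+jg=-m+g(j+n/m)$ must be an integer. So $m$ divides $n$, and we take $s=|m|$, $r=n/s$.\\
(2) The cases $j=r$ and $j=r-b$ give $|\sigma|\le\sigma'$ and $|a-\sigma|\le a-\sigma'$. Hence $\sigma=\sigma'$.
\end{proof}

From now on $v_t=z+\sum_{j=1}^Mt_jz^j$, where $M$ is large compared with the levels under consideration.

\begin{lemma}\label{lem:dense}
(1) Every potential is a limit of simple potentials with the same exponent.\\
(2) Suppose that a potential with $v=v_{t^0}$ is a limit of potentials of exponent $x$. Then it is a limit of simple potentials of exponent $x$ with $v=v_t$, $t\to t^0$.
\end{lemma}
\begin{proof}
(1) Near a pole of type $m$, a chain of $m$ local Darboux transformations with singular seeds removes the pole. Reverse the chain, perturbing each seed generically. A generic seed cancels all existing poles of type $1$, and its zeros create only poles of type $1$. We get local simple approximations of $u$.

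Let $\tau_i$ collect their roots. Near each pole, the approximation differs from the function defined by $(x,v,\tau_i)$ by a holomorphic function $v_i\to0$. System \eqref{eq:blz} involves only the values of $(D-g)v_i$ at the roots. By Hermite interpolation we may replace all the local $v_i$ by one polynomial in $z\C[z]$, of degree at most $\deg\tau_i$, which tends to $0$.\\
(2) Use (1), and then the same interpolation.
\end{proof}

\subsection{The family and its large momentum limit}
Let $W_\la$ be the Wronskian of the Hermite polynomials $He_{\la_i+\ell(\la)-i}$. The potentials $y^2/4-2(\log W_\la)''$ are pairwise distinct, and all their poles are apparent \cite{Ob}. Put
\begin{equation}\label{eq:scale}
\bar z=\frac{g^2h}{1-g},\qquad \e=(gP)^{-1/2},\qquad z=\bar z(1+\e y).
\end{equation}

\begin{proposition}\label{prop:family}
Let $(g,x)$ range in a compact set, let $R$ be large and let $t$ be small. There is a multiset $\mc S_N(x,t)$ of $|\mc P_N|$ potentials with $v=v_t$ and $\deg\tau=N$, continuous in $(g,x,t)$, with the following properties.\\
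(1) It contains every potential with $v=v_t$, exponent $x$ and $N$ nonzero roots.\\
(2) For fixed $(g,x)$ and generic $t$, its elements are simple, and their nonzero roots are a nondegenerate solution of \eqref{eq:blz} with the exponent $x'$. Those with $\tau(0)\ne0$ have multiplicity one.\\
(3) For large $|P|$, the multiset $\mc S_N(x):=\mc S_N(x,0)$ consists of distinct \emph{branches} labelled by $\la\in\mc P_N$. On the branch $\la$, the coefficients of $\tau$ are Laurent series in $1/P$, and the $y$-coordinates of the roots tend to the roots of $W_\la$. Moreover $\Jac$ extends holomorphically to $t=0$, and there
\[
1/\Jac=(\omega_\la+o(1))P^{-2N},\qquad \omega_\la\neq0 .
\]
\end{proposition}
\begin{proof}
(a) \emph{An a-priori bound.} Take a solution of \eqref{eq:blz} with $t$ negligible, and a small $\eta>0$. Group the roots into clusters by linking $z_j$ and $z_k$ when $|\log(z_j/z_k)|<\eta$. The function $z^{-3g/4}\varphi(z)$ has an odd polar part at $\log z=0$. Hence, in the sum of $z_k^{-3g/2}\Phi_k$ over a cluster, the singular interactions inside the cluster cancel. This gives
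\begin{equation}\label{eq:bound}
|(1-g)z_k-g^2\Delta|\le C\big(\eta^{-3}+\eta|z_k|+\eta|\Delta|\big).
\end{equation}
So, for $R$ large and $t$ small, no solution with roots in $|z|\le2R$ has a root in $|z|\ge R/2$.

(b) \emph{The family.} Let $\mc Z$ be the closure of the set of $(\tau,g,x,t)$ that solve \eqref{eq:blz} with distinct nonzero roots. It is irreducible, because \eqref{eq:blz} consists of $N$ independent affine conditions on $t$. By (a), the part of $\mc Z$ with roots in $|z|<R$ is proper over the parameters. Its fibres are compact analytic subsets of $\C^N$, hence finite. We define $\mc S_N(x,t)$ as the fibre of this branched covering, counted with local degrees. Continuity follows, and (1) follows from Lemma \ref{lem:dense}.

A pole of type $m$ has one parameter and imposes $m$ independent affine conditions on $t$. Therefore
\begin{equation}\label{eq:codim}
\text{poles of types $m_i$ occur in codimension at least }\textstyle\sum_i(m_i-1).
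\end{equation}
Together with Sard's theorem this proves (2). By Lemma \ref{lem:collapse}, no root is zero for generic $x$.

(c) \emph{Large momentum.} Taking $\eta=|\e|$ in \eqref{eq:bound} shows that the roots have bounded $y$-coordinates. Let $\tilde y=y+O(\e)$ be an affine function of $\xi$. After dividing by nonzero factors, \eqref{eq:blz} reads
\[
4\sum_{j\ne k}(\tilde y_k-\tilde y_j)^{-3}=B(\tilde y_k),\qquad B(\tilde y)=\tfrac12\tilde y+O(\e)+O(\tilde t).
\]
Here $\tilde t$ is a linear reparametrisation of $t$, and $B$ is holomorphic in $\tilde y,\e,\tilde t$ and in the symmetric functions of the roots. At $\e=0$ the term in $\tilde t$ is an arbitrary polynomial of degree less than $M$.

Let $\mc C_N$ be the smooth affine variety of conjugacy classes of pairs $(X,\Pi)$ of $N\times N$ matrices with $[X,\Pi]+1$ of rank one \cite{Wi}. Consider on it the holomorphic vector field $\dot X=\Pi$, $\dot\Pi=\frac12B(X)$. Where $X$ has simple eigenvalues $\tilde y_k$, this is the Calogero--Moser flow with external force $\frac12B$. Its zeros there are exactly our solutions.

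These zeros stay in a compact set. Indeed, the functions $\tr X^i\Pi^l$ generate the coordinate ring, and reordering a word changes its trace by terms of lower degree in $\Pi$ \cite{EG}. At a zero, the identity $\frac d{dt}\tr X^{i+1}\Pi^{l-1}=0$ therefore expresses $(i+1)\tr X^i\Pi^l$ by traces of lower degree in $\Pi$. Boundedness follows by induction on $l$.

At $\e=\tilde t=0$ the field generates the $\C^*$-action that scales $\Pi\pm X/2$ in opposite ways. This action has exactly $|\mc P_N|$ fixed points \cite{Wi}. Being isolated, they are nondegenerate zeros. So for small $(\e,\tilde t)$ there is exactly one zero near each of them, and every solution is one of these zeros.

The proof of Lemma \ref{lem:dense} shows that each $W_\la$ is a limit of solutions with simple roots, with $\e=0$ and $\tilde t\to0$. Hence the fixed points correspond bijectively to the $W_\la$, and each of the zeros has simple $X$ for generic $(\e,\tilde t)$. The covering therefore has degree $|\mc P_N|$.

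The symmetry $(\e,y)\mapsto(-\e,-y)$ preserves each branch, so $\tau$ is single valued in $P$. Finally, $P^{-2N}\Jac$ is the determinant of the linearised vector field, times a factor with a nonzero limit.
\end{proof}

We write $\mc S(x,t)$ for the sum over $N$ of the $\mc S_N(x,t)$, regarded as multisets of functions $u$. Statements about it are understood for one value of $u_0$ at a time.

\section{Poles falling into the origin}\label{sec:origin}

\subsection{An involution}
The following Proposition is the core of our treatment of irreducible modules.

\begin{proposition}\label{prop:reflect}
Assume that $r\ge1$ and $g,2g,\dots,rg\notin\Z$. Let $\sigma\equiv\sigma'\pmod2$ be integers with $\sigma'\le0$. For generic $t$, a potential $u$ with $v=v_t$ and exponent $x_{r,\sigma'}$ has the same multiplicity in $\mc S(x_{r,\sigma},t)$ and in $\mc S(x_{r,-\sigma},t)$.
\end{proposition}
\begin{proof}
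(a) \emph{For generic $t$, the monodromy of $\mc D^ru$ at $E=0$ is a nontrivial Jordan block.} The exponent of $\mc D^ru$ is $\sigma'$, so this is clear if $\sigma'=0$. Let $n=-\sigma'>0$. The coefficient of the logarithm is a nonzero multiple of the $n$-th Taylor coefficient of $\mc D^ru$, plus a polynomial in the lower ones.

At exponent $x$, the transformation $\mc D$ multiplies the $n$-th Taylor coefficient by $(x+g-n)/(x+n)$, again up to lower coefficients. These factors are finite and nonzero, since $x\notin\Z$ and $x+g\le0$ along our chain. For fixed roots, \eqref{eq:blz} leaves $t_1,\dots,t_n$ free. Hence the logarithm is absent only over a proper analytic subset of the $t$-space.

(b) \emph{The involution.} We work in the Sobolev space $H^1$ of the circle, which is a Banach algebra. Let $\tilde u$ be a potential close to $u$, with exponent $x_{r,\sigma}+\delta$ and $\delta\ne0$ small. Then $\mc D^r\tilde u$ has exponent $\sigma+\delta$. Change the sign of this exponent and apply $\mc D^{-r}$. The result $\mc R\tilde u$ is a potential of exponent $x_{r,-\sigma}-\delta$. The map $\mc R$ is holomorphic, and it is injective because the same recipe inverts it.

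The change of sign only exchanges the two Floquet solutions of $\mc D^r\tilde u$ at the first backward step. Without it we would return to $\tilde u$. By (a), the monodromy of $\mc D^r\tilde u$ is close to a Jordan block, and its eigenvalues differ by $O(\delta)$. So its two eigenlines are at distance $O(\delta)$. Consequently
\begin{equation}\label{eq:near}
\mc R\tilde u=\tilde u+O(\delta),
\end{equation}
uniformly for $\tilde u$ in a neighbourhood of $u$ independent of $\delta$.

(c) \emph{Counting.} Let $t^0$ be the generic parameter of $u$, and let $d,d'$ be the two multiplicities. Near $(\delta,t)=(0,t^0)$, the branch locus and the locus of multiple roots are contained in $\{\delta=0\}$. Hence for small $\delta\ne0$ we have $d$ distinct solutions $\tau_i(t)$ near $u$, of some degree $N$. They are holomorphic on a ball around $t^0$ that does not depend on $\delta$.

For $\eta$ in the Hardy space of the disc, let $u_i(t,\eta)$ be defined by the exponent $x_{r,\sigma}+\delta$, the polynomial $\tau_i(t)$, and
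\[
v=v_t+(D-g)^{-1}\big(z^{M-N+1}\tau_i(t)\,\eta\big).
\]
By \eqref{eq:blz} it is a potential. By division with remainder, the map $(t,\eta)\mapsto v$ has a uniformly invertible derivative at $(t^0,0)$. By \eqref{eq:near}, the positive Fourier part of $\mc Ru_i(t,\eta)$ is a holomorphic $O(\delta)$ perturbation of this map. By the inverse function theorem, it equals $v_{t^0}$ at some point $(t_i,\eta_i)=(t^0,0)+O(\delta)$.

The $u_i(t_i,\eta_i)$ are distinct. Indeed, if two were equal, their polynomials $\tau$ would agree; then their $t_i$ would agree by uniqueness of the remainder; and then their indices would agree. Their images under $\mc R$ are $d$ distinct elements of $\mc S(x_{r,-\sigma}-\delta,t^0)$ near $u$, by Proposition \ref{prop:family}(1). Thus $d\le d'$, and by symmetry $d=d'$.
\end{proof}

\subsection{The alternating sum}
In this subsection $g=a/b$, $0<r<b$ and $0<s<a$. Let $\mc S^\circ_{r,s}(t)$ be the part of $\mc S(x_{r,s},t)$ with $\tau(0)\ne0$. By definition, $\mult_{r,s}(u)$ is the number of its elements that tend to $u$ as $t\to0$ through generic values.

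\begin{theorem}\label{thm:alt}
(1) The multiplicity $\mult_{r,s}(u)$ is the coefficient of $u$ in
\begin{equation}\label{eq:alt}
\sum_{k\in\Z}\big[\mc S(x_{r,s+2ak},0)-\mc S(x_{r,-s+2ak},0)\big].
\end{equation}
(2) It vanishes unless $u\in\mc M_{a,b}$. For each $u\in\mc M_{a,b}$, it is positive for exactly one element of the Kac table.
\end{theorem}
\begin{proof}
(1) Consider \eqref{eq:alt} with a generic $t$ in place of $0$. By Lemma \ref{lem:collapse}, every potential in it has an exponent $x_{r,\sigma'}$ with $\sigma'\equiv s\pmod 2$.

If $\sigma'\le0$, the terms labelled $\sigma$ and $-\sigma$ cancel, by Proposition \ref{prop:reflect}. If $\sigma'\ge a$, we use the same Proposition together with $x_{r,\sigma}=-x_{b-r,a-\sigma}$; now the terms $\sigma$ and $2a-\sigma$ cancel. If $0<\sigma'<a$, Lemma \ref{lem:collapse}(2) shows that the potential occurs only for $\sigma=\sigma'=s$, with no zero root. So the sum equals $\mc S^\circ_{r,s}(t)$. Now let $t\to0$.

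(2) Call a potential \emph{log-free} if, for every $E$, its monodromy about $w=0$ is scalar. This property is closed, and it is preserved by Darboux transformations.

We first note that $\mc M_{a,b}$ is the set of log-free potentials with $v=z$. Indeed, a meromorphic ratio of solutions forces every finite singularity to be regular, with integer exponent difference and no logarithm. At a nonzero pole the difference must be odd. Otherwise the coefficient of the logarithm is a nonconstant polynomial in $E$. So the nonzero poles are apparent.

Every potential of exponent $x_{r,s}$ is log-free. This is the observation of \cite{DDGT}: the Frobenius series involve only the powers $w^{ia+jb}$ with $i,j\geq0$, and the exponent difference $|sb-ra|$ is not among them. Hence $\mult_{r,s}(u)>0$ implies $u\in\mc M_{a,b}$.

\emph{Existence.} Let $u\in\mc M_{a,b}$. Its exponent is $x_{r,\sigma'}$ with $0\le r<b$ and $\sigma'\in\Z$. If $r=0$, the monodromy in $z$ at $E=0$ is $\pm1$. This is impossible: the solution that decays like $e^{-2\sqrt z}$ on the positive axis grows after one turn. So $r>0$.

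Suppose that $\sigma'\le0$. The potential $\mc D^ru$ is log-free with exponent $\sigma'$. Hence $\sigma'<0$, and its monodromy in $z$ at $E=0$ is scalar. We return from $\mc D^ru$ to $u$ by using the recessive solution at the first backward step. Any other solution leads, after $r$ backward steps, to a log-free potential of exponent $x_{r,-\sigma'}$. We call it a \emph{reflection} of $u$. Since the recessive solution is a limit of the others, $u$ is a limit of its reflections.

If $\sigma'\ge a$, we use $\mc D^{r-b}$ in the same way. We find $\sigma'>a$, and reflections of exponent $x_{r,2a-\sigma'}$. Finitely many reflections bring $\sigma'$ to an integer $s$ with $0<s<a$. So $u$ is a limit of potentials of exponent $x_{r,s}$. By Lemma \ref{lem:dense}(2), $\mult_{r,s}(u)>0$.

\emph{Uniqueness.} Suppose that $u$ is also a limit of potentials $u_i$ of exponent $x_{r_1,s_1}$, with $(r_1,s_1)$ in the Kac table. By Lemma \ref{lem:collapse}, after replacing $(r_1,s_1)$ by $(b-r_1,a-s_1)$ if necessary, $r_1=r$ and $s_1\equiv s\pmod2$.

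The $u_i$ are log-free. So we can accompany each reflection of $u$ by the same chain of transformations of $u_i$, with convergent seeds that are not recessive at the resonant step. This does not change the exponent $x_{r,s_1}$. In the end a potential of exponent $x_{r,s}$ is a limit of potentials of exponent $x_{r,s_1}$. Lemma \ref{lem:collapse}(2) gives $s_1=s$.
\end{proof}

\section{Heat invariants and a residue formula}\label{sec:heat}

\subsection{Normal sequences}
Define functions $Q_m$ on partitions by
\[
\sum_{m\ge0}Q_m(\la)\frac{S^m}{m!}=S\sum_{i\ge1}e^{S(\la_i-i+\frac12)} .
\]
Thus $Q_0=1$, $Q_1=0$ and $Q_2=2|\la|-\frac1{12}$. We give $Q_m$ weight $m$, and put
\[
q_j=-2\binom{1/2}{j+2}Q_{j+2}.
\]
We use the following known facts.
\begin{itemize}
\item[(F1)] The $Q_m$, $m\ge2$, are algebraically independent and separate partitions. Also $Q_m(\la')=(-1)^mQ_m(\la)$.
\item[(F2)] The normalised character $\Ch_\mu$ is a polynomial in the $Q_m$ of weight $|\mu|+\ell(\mu)$, with the parity of this number. It vanishes for $|\la|<|\mu|$, and equals $|\mu|!\,\chi_\la(\mu)/\dim\la$ for $|\la|=|\mu|$ \cite{IO}.
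\item[(F3)] Let $Z$ be the algebra of functions on $\mc P_N$. Let $Z^{\le d}$ be the span of the $\Ch_\mu$ with $\mu\in\mc P_N$ and $\ell(\mu)\ge N-d$. Then $Z^{\le d}$ consists of the polynomials of degree at most $d$ in $q_1,\dots,q_{N-1}$, where $\deg q_j=j$. This is the description of the class algebra by Jucys--Murphy elements \cite{Mu}.
\end{itemize}
We also let $Z_l$ be the span of the $\Ch_\mu$ with $\mu\in\mc P_N$ and $\ell(\mu)\le l$.

We shall consider families of Laurent series in $1/P$, one for each branch $\la$. Such a family $f$ has \emph{order} $\le d$ if $f=f_0(\la)P^d+O(P^{d-1})$. We call $f_0$ its leading coefficient. For a sequence $J=(J_k)_{k\ge1}$ of such families, with $J_0=1$, set
\[
K_n=\sum_{k=0}^n\binom nk(-h)^{n-k}J_k,\qquad G_j=\sum_{n=1}^{j+1}\binom{1/2}nh^{j+1-n}K_n .
\]

\begin{definition}
The sequence $J$ is \emph{normal} if $J_1=h+|\la|-\frac1{24}$ and $G_j=q_jP^j+O(P^{j-1})$ for all $j$. Given the formula for $J_1$, this is equivalent to
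\begin{equation}\label{eq:normal}
K_n=Q_nP^n+O(P^{n-1}),\qquad \sum_{n\ge1}\binom{1/2}nh^{-n}K_n=0 .
\end{equation}
\end{definition}

For a normal sequence and $m\geq2$, the family
\[
\mathsf K_m=\sum_k\binom mk(-J_1)^{m-k}J_k
\]
is $Q_mP^m+O(P^{m-1})$, and it does not involve $h$. Let $\mc A_d$ be the span of the monomials $J_1^i\prod\mathsf K_{m_l}$ with $2i+\sum m_l\le d$. Its elements have order $\le d$ on all levels, and they involve only $J_1,\dots,J_d$. Furthermore,
\begin{equation}\label{eq:lift}
\parbox{0.8\textwidth}{every polynomial in the $Q_m$ of weight at most $d$, and of the parity of $d$, is the leading coefficient of an element of $\mc A_d$.}
\end{equation}
By (F1), the $J_k$ are algebraically independent.

In our two examples the branches form a finite covering of the $h$-line, and the $J_k$ are regular functions on it. This has two consequences for a polynomial in $h$ and the $J_k$, on a given level. If its order is negative, it vanishes. If its order is $\le d$, then $f_0(\la')=(-1)^df_0(\la)$, because $P\mapsto-P$ exchanges $\la$ and $\la'$.

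\subsection{Heat invariants}
\begin{proposition}\label{prop:heat}
There are real polynomials $\mc I_k(u_0,\dots,u_{1-k})$, continuous in $g\in(0,1)$, which form a normal sequence on the branches of Proposition \ref{prop:family}. Each $\mc I_k$ is a nonzero multiple of $u_{1-k}$ plus a polynomial in the preceding variables.
\end{proposition}
\begin{proof}
(a) \emph{Definition.} Let
\[
\mathsf k=(4\pi\theta)^{-1/2}e^{-\theta V}\sum_{n\geq0}\theta^nb_n(V',V'',\dots)
\]
be the formal diagonal heat kernel of $-\partial_\xi^2+V$. The polynomial $b_n$ has weight $2n$ if $V^{(i)}$ has weight $i+2$. So each of its monomials has at most $2n/3$ factors.

Put $Y=g\theta z^{-g}$ and write $\mathsf k=(4\pi\theta)^{-1/2}e^{-Yz/g}H(Y,z)$. The coefficient of $Y^n$ in $H$ is rational in $z$, regular at $0$, and $O(z^{2n/3})$ at infinity. At fixed $\theta$ we have $d(z^{g/2}e^{-Yz/g}G)=e^{-Yz/g}\,\nabla G\,d\xi$, where
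\[
\nabla=z\partial_z-gY\partial_Y+\frac g2-\frac{1-g}gYz .
\]
For $n\ge\max(m,0)$ define $\mc N(Y^nz^m)=\gamma_{n,m}Y^{n-m}$, with
\[
\gamma_{n,0}=1,\qquad (1-g)\gamma_{n+1,m+1}=g\big(m-gn+\tfrac g2\big)\gamma_{n,m}.
\]
This makes sense because the last factor is nonzero for $m<0$. We have $\mc N\circ\nabla=0$. Expanding $H$ at $z=\infty$, we set
\[
\mc N(H)=\sum_k\mc I_k\frac{(-Y)^k}{k!},\qquad \mc K(Y):=e^{hY}\mc N(H)=\sum_nK_n\frac{(-Y)^n}{n!}.
\]
If $u_{-i}$ has weight $i+1$, then $\mc I_k$ has weight at most $k$. A direct computation gives $\mc I_1=u_0/g-\frac1{24}$. The last claim of the Proposition will follow from these weights and from algebraic independence.

(b) \emph{Removing the poles.} If $V=f^2+f'$ and $\tilde V=f^2-f'$, the intertwining relation gives
\begin{equation}\label{eq:intertwine}
\partial_\theta(\mathsf k-\tilde{\mathsf k})=\partial_\xi\big(\tfrac12\partial_\xi-f\big)\mathsf k .
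\end{equation}
Only half-integer powers of $\theta$ occur, so $\mathsf k$ and $\tilde{\mathsf k}$ have the same residues. An apparent pole can be removed by Darboux transformations. Hence $\mathsf k\,d\xi$ has no residues at the roots of $\tau$.

Now use the variables \eqref{eq:scale} and $S=PY$. The coefficients of $e^{hY}H$ in $S$ are holomorphic in $\e$. At $\e=0$ they are those of $(4\pi S)^{1/2}e^{Sy^2/4}\mathsf k_\la$, where $\mathsf k_\la$ is the heat kernel of $y^2/4-2(\log W_\la)''$ at time $S$. The operator $\nabla_h=e^{hY}\nabla e^{-hY}$ becomes
\[
\e\nabla_h=\partial_y-\tfrac12Sy+\e\big(y\partial_y-gS\partial_S+\tfrac g2\big).
\]
As there are no residues, $e^{hY}H=\e\nabla_hG$ has a meromorphic solution $G$ on a $y$-disc containing the roots. Let $G_-$ be the sum of its polar parts. It is given by contour integrals, so it is holomorphic in $\e$.

The difference $e^{hY}H-\e\nabla_hG_-$ is a series of monomials $S^ny^m$ with $0\le m\le2n/3$. Subtracting multiples of $\e\nabla_h(S^{n-1}y^{m-1})$, we remove all those with $m>0$. Only finitely many terms contribute to each power of $S$. We obtain
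\begin{equation}\label{eq:reduce}
e^{hY}H=\mc K(S/P)+\e\nabla_hG ,
\end{equation}
with a new $G$, where the $y$-independent term is identified by applying $\mc N e^{-hY}$. All coefficients are holomorphic in $\e$, and the coefficient of $S^n$ in $G$ is $O(y^{2n/3})$.

(c) \emph{The leading coefficient.} At $\e=0$, expand \eqref{eq:reduce} at $y=\infty$ and integrate formally against $e^{-Sy^2/4}$. By this we mean that odd powers of $y$ give $0$, and even powers, positive or negative, give the usual Gamma values. This operation kills derivatives. Therefore $\mc K(S/P)\to S\,\Theta_\la$, where $\Theta_\la$ is the formal integral of $\mathsf k_\la$.

By Mehler's formula, $\Theta_\emptyset=\sum_{n\geq0}e^{-S(n+1/2)}$. Consider a Darboux transformation whose seed is a Hermite eigenfunction of energy $E_0$. By \eqref{eq:intertwine}, $e^{SE_0}(\Theta-\tilde\Theta)$ is constant. The constant is $1$, because $\Theta\sim1/S$ and $\tilde V-V\to1$ at infinity. So the transformation deletes the term $e^{-SE_0}$.

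Deleting the levels that define $W_\la$, and shifting the energy by $\ell(\la)$, gives $\Theta_\la=\sum_ie^{S(\la'_i-i+1/2)}$. By (F1), this is the first half of \eqref{eq:normal}.

(d) \emph{The second half of \eqref{eq:normal}.} Set $z=0$, that is $y=-1/\e$, in \eqref{eq:reduce}. The coefficient of $Y^n$ in each term is then $O(P^{4n/3})$, up to a fixed power of $P$. So we can apply the functional
\[
Y^n\mapsto(-1)^nn!\binom{1/2}nh^{-n},
\]
which converges in $\C((P^{-1/2}))$. It kills the image of $\nabla_h|_{z=0}=g(\frac12-Y\partial_Y+hY)$. It sends $\mc K$ to $\sum_{n\ge0}\binom{1/2}nh^{-n}K_n$.

On the left, $H(Y,0)$ is the heat density of $(\nu^2-\frac14)\xi^{-2}$, with $\nu=x/g$. By the Hankel expansion of the Bessel function $I_\nu$,
\[
H(Y,0)=\sum_kA_k\frac{(-hY)^k}{k!},\qquad A_k=\nu^{-2k}\frac{\Gamma(\nu+k+\frac12)}{\Gamma(\nu-k+\frac12)} .
\]
The Stirling expansion of $A_k$ in $1/\nu$ has coefficients polynomial in $k$. Applied to $e^{hY}H(Y,0)$, our functional gives their Newton series at $k=\frac12$. Its value is $A_{1/2}=1$, as required.
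\end{proof}

\subsection{A residue formula}
In this subsection $g$ is transcendental.

\begin{lemma}\label{lem:rings}
System \eqref{eq:blz} with $v=0$, $N=rs$ and $\Delta=\Delta_{r,s}$ has a solution $\zeta$ with distinct nonzero components, at which the Jacobian with respect to $(\zeta_1,\dots,\zeta_{N-1},\Delta)$ is invertible.
\end{lemma}
\begin{proof}
The statement is algebraic over $\mathbb Q(g)$, so it suffices to prove it for small $g$. Take $r$ regular polygons $\zeta^s=\rho_i$, with $\rho_i/\rho_{i+1}=g^2\eta_i$. Summing $\varphi$ over the polygons and dividing by $g^2$, the system becomes
\[
2s^3(\eta_i-\eta_{i-1})-s(i-1)=\Delta-\Delta_{1,s}+O(g),\qquad 1\le i\le r,
\]
with $\eta_0=\eta_r=0$. At $g=0$ this is an invertible linear system in the $\eta_i$ and $\Delta-\Delta_{1,s}$. Its solution has $\eta_i=i(i-r)/(4s^2)\ne0$. So we obtain a solution for small $g$, nondegenerate within the $\Z_s$-symmetric configurations.

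On the other $\Z_s$-isotypic components, the Jacobian tends to a direct sum of graph Laplacians, one for each polygon. Their weights are $D\varphi(e^{i\phi})|_{g=0}=\partial_\phi^2\big(\frac12\sin^{-2}\frac\phi2\big)>0$. So these blocks are invertible too.

Finally, we have $x=s+O(g)$. Comparing the monodromies at $0$ and $\infty$ gives $m(m+x)=grs$ with $m\in\Z$. For small $g$ this forces $m=-s$, that is $x=x_{r,s}$.
\end{proof}

We call the elements of $\mc S_{N-rs}(x_{r,-s})$, for $r,s\geq1$ and $rs\le N$, the \emph{Kac points} of level $N$.

\begin{proposition}\label{prop:residue}
(1) $\mc S_{N-rs}(x_{r,-s})$ is contained in $\mc S_N(x_{r,s})$.\\
(2) Assume that the Kac points of level $N$ are distinct. Let $f$ be a polynomial in $h$ and the $u_{-i}$ which vanishes at them, and which has order $\le d<2N$ on level $N$. Then $\sum_\la\omega_\la f_0(\la)=0$.
\end{proposition}
\begin{proof}
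(1) Let $t$ be generic and $u\in\mc S_{N-rs}(x_{r,-s},t)$. By Lemma \ref{lem:collapse}(1) it has no zero root, so it is a nondegenerate solution. Add $rs$ roots near $\epsilon\zeta$. At $\epsilon=0$, system \eqref{eq:blz} splits into the system for $u$ and the system of Lemma \ref{lem:rings}. The implicit function theorem gives a curve of solutions with $\Delta=\Delta_{r,s}+\delta(\epsilon)$. So $u\in\mc S_N(x_{r,s},t)$, and we let $t\to0$.

(2) Consider the meromorphic function
\[
\langle f\rangle(x,t)=\sum_{\mc S_N(x,t)}f/\Jac .
\]
We examine it at generic points of hypersurfaces. Solutions with distinct nonzero roots contribute a Grothendieck residue, which is holomorphic in the parameters \cite[Chapter 5]{GH}. By Lemma \ref{lem:collapse}(1) and \eqref{eq:codim}, two other cases can occur.

(a) \emph{One triple root.} Let $\bar\xi$ be the mean of the three colliding $\xi$-coordinates. Let $X^3+\sigma_2X+\sigma_3$ vanish at the centred coordinates, and put $\mathsf D=-4\sigma_2^3-27\sigma_3^2$. Up to invertible factors, the equations are the components of a one-form. This form is $d(18\sigma_2^2/\mathsf D)$ plus a holomorphic symmetric one-form. Contracting with the Euler field shows that $\sigma_2^2/\mathsf D\to0$ as the roots merge. Hence $\kappa=\sigma_2/\sigma_3\to0$.

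In the coordinates $(\bar\xi,\sigma_3,\kappa)$ the form is holomorphic, since
\[
\sigma_2^2/\mathsf D=-\kappa^2/(27+4\kappa^3\sigma_3).
\]
The squared Jacobian of this change of coordinates is a constant times $\mathsf D/\sigma_3^2$, which is invertible. The zeros with $\sigma_3=0$ are given by $\kappa=0$ and the conditions for an apparent pole of type $2$. So all zeros are isolated, and generically none has $\sigma_3=0$. The contribution is again a Grothendieck residue.

(b) \emph{The hyperplane $\Delta=\Delta_{r,s}$.} By Lemma \ref{lem:collapse}(1), the elements with a zero root are the potentials $u$ of part (1). By Proposition \ref{prop:reflect} each has multiplicity one. So the curve constructed in (1) is the only branch through it.

On this curve $\delta\not\equiv0$, since the fibres are finite. By Cramer's rule, $\Jac$ is $\epsilon\,\delta'(\epsilon)$ times an invertible function. Hence $\Jac\asymp\delta$. Thus $\langle f\rangle$ has at most a simple pole. Its residue is holomorphic in $t$, and for generic $t$ it has the form $\sum_uc_u(t)f(u)$.

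The Kac points are distinct at $t=0$. Testing on interpolating polynomials shows that the $c_u(t)$ are holomorphic there. So for our $f$ the residue vanishes at $t=0$.

It follows that $\langle f\rangle(x,0)$ is entire. By Proposition \ref{prop:family}(3) it equals $P^{d-2N}\big(\sum\omega_\la f_0(\la)+o(1)\big)$ at infinity. Liouville's theorem concludes the proof.
\end{proof}

\section{The Quantum KdV Hamiltonians at large momentum}\label{sec:kdv}
In this section $c$ is arbitrary. For large $|P|$ we identify $V_N(\Delta)$ with level $N$ of the Fock space $\C[a_{-1},a_{-2},\dots]$. Here $[a_m,a_n]=m\delta_{m+n,0}$, $a_0=P$, and for $n\neq0$
\[
L_n=\tfrac12\sum_m:a_ma_{n-m}:+\varrho\,na_n,\qquad c=1-12\varrho^2.
\]
Let $\sj=\sum_{n\ne0}a_ne^{-in\phi}$, and let $\oint$ be the average over $\phi$. A \emph{local} operator is the average of a normally ordered differential polynomial in $\sj$, with coefficients in $\C[P]$.

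The operator $I_{2k-1}$ is local and even under $(P,\sj)\mapsto(-P,-\sj)$. Its part of highest total degree in $(P,\sj)$ is $\oint\big(\frac12(P+\sj)^2\big)^k$ \cite{BLZ96,FF96}.

Identify $a_{-n}$ with the $n$-th power sum. There are local operators
\[
\hat Q_m=\textstyle\oint:\sj^m:+\text{ terms of lower degree},
\]
of parity $(-1)^m$, which act on the Schur function $s_\la$ by $Q_m(\la)$ \cite{Du}. On each level, $I_3$ is a scalar plus $P\hat Q_3+O(1)$.

\begin{lemma}\label{lem:hopf}
If a local operator commutes with $I_3$, the coefficient of its highest power of $P$ is a linear combination of the $\hat Q_m$.
\end{lemma}
\begin{proof}
That coefficient commutes with $\hat Q_3$. So its part of highest degree in $\sj$ is a conserved functional of the Hopf equation. Its variational derivative is therefore constant along characteristics. On a generic jet, the derivatives of $\sj$ are rational functions of time along a characteristic, and they tend to $0$, while $\sj$ is constant. Hence the variational derivative depends only on $\sj$. The functional is thus a multiple of $\oint\sj^m$. Subtract the corresponding multiple of $\hat Q_m$ and repeat.
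\end{proof}

\begin{proposition}\label{prop:kdv}
(1) Near $P=\infty$, the joint spectrum on $V_N(\Delta)$ consists of branches labelled by $\mc P_N$. There is a normal sequence
\[
J_k=I_{2k-1}+\text{a polynomial in }I_1,\dots,I_{2k-3},
\]
with degrees bounded independently of $c$.\\
(2) Let a polynomial in $h$ and the $J_k$ have order $\le d$ on level $N$. Then on this level it equals a polynomial of degree at most $d$ in $h,G_1,\dots,G_{N-1}$, where $\deg h=2$ and $\deg G_j=j$.\\
(3) For transcendental $g$ and $r,s\ge1$, the joint spectrum on $V_N(\Delta_{r,-s})$ is simple.
\end{proposition}
\begin{proof}
(1) Give weight $2$ to $h$ and weight $2k$ to $I_{2k-1}$. This bounds the total degree in $(P,\sj)$. Form $G_j$ from the sequence $(I_{2k-1})_k$. It is local and even.

Its part of degree $2j+2$ is obtained by replacing $K_n$ with $\oint(P\sj+\sj^2/2)^n$. With this replacement, the series in \eqref{eq:normal} sums to $\oint\sj/P=0$. So this part is
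\[
-2\binom{1/2}{j+2}P^j\oint\sj^{j+2}+O(P^{j-1}).
\]
The remaining terms have degree at most $2j$. By Lemma \ref{lem:hopf}, an unwanted leading term is a combination of terms $P^d\hat Q_m$ with $d\ge j$, $m\le2j-d$ and $m\equiv d\pmod 2$. By induction on $j$, we cancel these terms with elements $h^i$ and $h^i\hat G_{m-2}$ of weight at most $2j$. We obtain operators
\[
\hat G_j=-2\binom{1/2}{j+2}P^j\hat Q_{j+2}+O(P^{j-1}).
\]
The $\hat Q_m$ have simple joint spectrum. So the joint eigenvectors converge to the $s_\la$, and they define the branches.

The elements $h,\hat G_0,\hat G_1,\dots$ generate $\C[h,I_1,I_3,\dots]$, compatibly with weights, and their leading terms are algebraically independent. Hence an element of weight $\le w$ and exact order $d$ has a leading coefficient which is a polynomial in the $Q_m$, of weight at most $w-d$ and of the parity of $d$.

Put $J_1=I_1$. Suppose that $J_l$ has been chosen for $l<k$, with $J_l-I_{2l-1}$ of weight at most $2l-2$, and that $G_0,\dots,G_{k-2}$ have the required form. Try $J_k=I_{2k-1}$. Then $G_{k-1}-\hat G_{k-1}$ has weight at most $2k-2$. If its order is $d\ge k-1$, its leading coefficient has weight at most $2k-2-d\le k-1\le d$. As in \eqref{eq:lift}, we cancel it by adding to $J_k$ a polynomial in $J_1,\dots,J_{k-1}$ of weight at most $2k-2$. After finitely many steps $G_{k-1}$ has the required form.

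(2) Let $L_{-\mu}|\Delta\rangle$ be the PBW basis, and let $W$ be the coefficient of $L_{-1}^N|\Delta\rangle$ in it. We have $P^{-\ell(\mu)}L_{-\mu}|\Delta\rangle\to a_{-\mu}$. So for $f$ of order $\le d$,
\begin{equation}\label{eq:W}
W\big(fL_{-\mu}|\Delta\rangle\big)=P^{d+\ell(\mu)-N}\Big(\frac1{N!}\sum_\la f_0(\la)\chi_\la(\mu)\dim\la+o(1)\Big).
\end{equation}
The left side is a polynomial in $h$. Hence the sum vanishes when $\ell(\mu)<N-d$. By orthogonality of characters, $f_0\in Z^{\le d}$. By (F3) and parity, we lower the order of $f$ by subtracting a polynomial of degree $d$ in $h,G_1,\dots,G_{N-1}$. We repeat until the order is negative.

(3) Choose monomials $f_\nu$ in the $G_j$ whose leading coefficients form a basis of $Z$ adapted to the filtration $Z^{\le d}$. By \eqref{eq:W}, the determinant of the matrix $W(f_\nu L_{-\mu}|\Delta\rangle)$ is a polynomial in $h$ with a nonzero limit at infinity. So it is a nonzero constant. Thus $W$ is cyclic for the Hamiltonians, for every $c$ and $\Delta$.

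At $g=-s/r$ we have $c\ge25$ and $\Delta_{r,-s}>0$. The module is then unitary and the Hamiltonians are Hermitian. Together with cyclicity, this makes the joint spectrum simple. Simplicity is a Zariski open condition on $g$, defined over $\mathbb Q$, so it holds for transcendental $g$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
We need one more preparatory Lemma.

\begin{lemma}\label{lem:cut}
Let $l<N$. A subspace of $Z_l$ that is stable under multiplication by $q_1,\dots,q_l$ is zero.
\end{lemma}
\begin{proof}
The map $f\mapsto\sum_\la f(\la)\dim\la\;s_\la$ identifies $Z_l$ with the polynomials of level $N$ and degree at most $l$ in the $a_{-n}$. It identifies multiplication by $Q_m$ with $\hat Q_m$. The operator $\hat Q_{m+1}$ raises the degree by at most $m-1$. Its top part is a multiple of the derivation
\[
C_m=\sum(n_1+\dots+n_m)\,a_{-n_1}\cdots a_{-n_m}\frac{\partial}{\partial a_{-n_1-\dots-n_m}} .
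\]
Suppose the subspace is nonzero. Take an element of maximal degree, and let $\Psi$ be its top homogeneous part. Then $C_m\Psi=0$ for $2\le m\le l+1$.

Since $C_ma_{-1}=0$, we may divide $\Psi$ by the largest possible power of $a_{-1}$. The quotient has some degree $k$ with $1\le k\le l$, because $l<N$, and some level $N_1$. It contains a monomial $a_{-\mu}$ with all $\mu_i\ge2$. Denote its symmetric coefficients by $\Psi(n_1,\dots,n_k)$. For a composition $n$ of $N_1$ put
\[
\Sigma(n)=\sum_{|T|=k-1}\big(N_1-|n_T|\big)\,\Psi\big(N_1-|n_T|,n_T\big),
\]
where $n_T$ runs over the subfamilies of $k-1$ parts of $n$. The equation $C_m\Psi=0$ says that $\Sigma(n)=0$ whenever $n$ has $k-1+m$ parts. On the other hand $\Sigma(\mu)=N_1\Psi(\mu)\ne0$.

For $A\subset\{1,\dots,k\}$, let $\mu^A$ be obtained by splitting each $\mu_i$, $i\in A$, into $(1,\mu_i-1)$. Each term of $\Sigma$ involves only $k-1$ parts. Hence $\sum_A(-1)^{|A|}\Sigma(\mu^A)=0$. But only $A=\emptyset$ contributes, a contradiction.
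\end{proof}

\subsection{Rigidity}
\begin{proposition}\label{prop:rigid}
Let $g\in(0,1)$ be transcendental. There is a sequence
\[
J'_k=\mc I_k+\text{a polynomial in }\mc I_1,\dots,\mc I_{k-1},
\]
with degrees bounded independently of $g$, such that $J_k'$ on the monster branch $\la$ equals $J_k$ on the Quantum KdV branch $\la$, for all $k$ and $\la$.
\end{proposition}
\begin{proof}
We start from $J'=\mc I$ and modify it level by level, keeping it normal. Primes refer to the monster side, and $\mc A_d$ is formed from $\mc I$. Assume that $J'=J$ on all levels below $N$.

By analytic continuation, the two multisets of values agree for all $h$ on those levels. By Proposition \ref{prop:kdv}(3), the Kac points of level $N$ are then distinct. Moreover, $V_{N-rs}(\Delta_{r,-s})$ embeds in $V_N(\Delta_{r,s})$. Therefore
\begin{equation}\label{eq:transfer}
\parbox{0.8\textwidth}{if $\Psi(h,J)=0$ on $V_N(\Delta)$ for all $h$, then $\Psi(h,J')$ vanishes at the Kac points of level $N$.}
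\end{equation}

(a) \emph{Functions vanishing at the Kac points.} We claim the following, and we assume it inductively on the lower levels.

\emph{Let $f$ be a polynomial in $h$ and the $u_{-i}$, of order $\le d$ on level $N$, which vanishes at the Kac points. Then $f_0\in Z_{d-N}$. Moreover, $f$ agrees on level $N$ with an element of $\mc A_d$ that vanishes on all lower levels.}

For $\mu\in\mc P_N$, take by \eqref{eq:lift} and (F2) an element of $\mc A_{N+\ell(\mu)}$ with leading coefficient $\Ch_\mu$. On each lower level its order is smaller. If it vanishes below some level, it vanishes at the Kac points of that level. So the inductive claim lets us correct it successively on the levels $0,\dots,N-1$. We obtain $\mathsf C_\mu\in\mc A_{N+\ell(\mu)}$, with leading coefficient $\Ch_\mu$, which vanishes on all levels below $N$.

Apply Proposition \ref{prop:residue}(2) to $f$ times monomials in the $G'_j$. By (F3), $f_0$ is orthogonal to $Z^{\le2N-d-1}$ for the nondegenerate form with weights $\omega_\la$. This orthogonal complement has the dimension of $Z_{d-N}$. It contains $Z_{d-N}$, by the same argument applied to the $\mathsf C_\mu$. Hence $f_0\in Z_{d-N}$.

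By parity, we can lower the order of $f$ by subtracting a combination of the $\mc I_1^i\mathsf C_\mu$ that lies in $\mc A_d$. Iterating proves the claim.

(b) \emph{On level $N$, we have $G'_j=G_j$ for $j<N$.} Suppose not. By normality, there is $m\ge1$ such that
\[
G_j'-G_j=\mathsf d_j(\la)P^{j-m}+O(P^{j-m-1}),\qquad 1\le j<N,
\]
with some $\mathsf d_j\ne0$. Let $\mathsf d$ be the derivation from the free polynomial ring $\C[q_1,\dots,q_{N-1}]$ to $Z$ with $\mathsf d(q_j)=\mathsf d_j$.

Let $\Psi$ be a polynomial of degree at most $d$, and of the parity of $d$, which vanishes on $\mc P_N$. Replace $q_j$ by $G_j$, and make the result homogeneous of degree $d$ with powers of $2h$. On $V_N(\Delta)$ it has order $\le d-1$. By Proposition \ref{prop:kdv}(2), adding terms of lower degree gives an exact relation $\hat\Psi(h,G)=0$. Then
\[
\hat\Psi(h,G')=\mathsf d(\Psi)P^{d-m}+O(P^{d-m-1}).
\]
By \eqref{eq:transfer} and (a),
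\begin{equation}\label{eq:der}
\mathsf d(\Psi)\in Z_{d-m-N}.
\end{equation}

Choose monomials that form a basis of $Z$ adapted to the filtration $Z^{\le d}$. They have degree at most $N-1$, and they define a linear section $\iota$ from $Z$ to the polynomial ring. Put $X=\mathsf d\circ\iota$. Apply \eqref{eq:der} to the relations $q_j\,\iota(f)-\iota(q_jf)$, for $f$ in this basis. We find that the operator
\[
\delta_j=\mathsf d_j+[q_j,X]
\]
on $Z$ has image in $Z_{j-2}$.

We show by induction on $j$ that $\delta_j=0$. In the basis of points of $\mc P_N$, the operator $\mathsf d_i$ is diagonal and $[q_i,X]$ has zero diagonal. So $\delta_i=0$ means that both vanish. If this holds for all $i<j$, then $\delta_j$ commutes with $q_1,\dots,q_{j-1}$. Its image is stable under them, and it is zero by Lemma \ref{lem:cut}. Hence all $\mathsf d_j$ vanish, a contradiction.

(c) \emph{The higher $G_j$.} Let $j\ge N$ be the first index with $G_j'\ne G_j$ on level $N$. By Proposition \ref{prop:kdv}(2), on this level $G_j$ is a polynomial in $h,G_1,\dots,G_{N-1}$. By (b) and \eqref{eq:transfer}, $G_j-G_j'$ is therefore a polynomial function on the monster side that vanishes at the Kac points. It has order $\le j-1$.

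By (a), it is the restriction of some $\mathsf E\in\mc A_{j-1}$ that vanishes on the lower levels. As it is nonzero, (a) also gives $j>N$. Replace $J'_k$ by
\[
J_k'+\mathsf E\,\pi(k)\,\mc I_1^{k-j-1},\qquad \pi(k)=\binom{1/2}{j+1}^{-1}\frac{2k-1}{2j+1}\binom k{j+1}.
\]
This changes nothing for $k\le j$, and nothing on the lower levels. It adds $\mathsf E$ to $G_j'$.

The sequence stays normal. Indeed, the change of $K'_n$ is $\mathsf Eh^{n-j-1}$ times the $n$-th finite difference at $k=0$ of $\pi(k)(\mc I_1/h)^{k-j-1}$. Since $\deg\pi=j+2$ and $\mc I_1/h=1+O(h^{-1})$, the change is $O(h\mathsf E)$. It is $O(\mathsf E)$ for $n=j+1$. So the first half of \eqref{eq:normal} persists. The series in \eqref{eq:normal} changes by a Newton series evaluated at $k=\frac12$, which is zero because $\pi(\frac12)=0$.

We proceed with the next $j$, and then with the next level. The term $J'_k$ is modified only at the finitely many steps with $N<j<k$. So the process converges, with bounded degrees.
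\end{proof}

\subsection{Verma modules}
\begin{proof}[Proof of Theorem \ref{thm:verma}]
Let $g$ be transcendental. By Propositions \ref{prop:kdv}(1) and \ref{prop:rigid}, there are polynomials
\[
F_k=\mc I_k+\text{a polynomial in }\mc I_1,\dots,\mc I_{k-1},
\]
of bounded degree, which give the eigenvalues of $I_{2k-1}$ on all branches. By analytic continuation they give the joint spectrum for all $x$. On both sides the branches are real for real $P$. By algebraic independence, the $F_k$ are real.

Now let transcendental values $g_i$ tend to an arbitrary $g\in(0,1)$. The multisets $\mc S_N(x)$ and the joint spectra are continuous in $g$. Suppose that the coefficients of some $F_k$ were unbounded. Dividing by the largest one and passing to the limit, we would get a nonzero polynomial in $\mc I_1,\dots,\mc I_{k-1}$ that vanishes on all branches at $g$. This contradicts Proposition \ref{prop:heat}, since normal sequences are algebraically independent.

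So along a subsequence all the $F_k$ converge, and the equality of multisets passes to the limit. The triangular form follows from Proposition \ref{prop:heat}. The formula for $F_2$ follows by comparing levels $0$ and $1$, where \eqref{eq:blz} gives $z_1=g^2\Delta/(1-g)$.
\end{proof}

\subsection{Minimal models}
\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
By Feigin and Fuchs \cite{FFu}, the module $L_{r,s}$ has a resolution by Verma modules. Its even terms have highest weights $\Delta_{r,s+2ak}$ and its odd terms have highest weights $\Delta_{r,-s+2ak}$, with $k\in\Z$. The Hamiltonians act on this resolution, which is finite-dimensional for each eigenvalue of $L_0$. So the joint spectrum on $L_{r,s}$, with multiplicities, is the alternating sum of the joint spectra on these Verma modules.

By Theorem \ref{thm:verma}, this is the image of \eqref{eq:alt} under $u\mapsto(F_k(u))_k$. The latter map is injective, by the triangular form of the $F_k$. Theorem \ref{thm:main} now follows from Theorem \ref{thm:alt}.

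Part (1) of the Corollary follows from \eqref{eq:alt} and $|\mc S_N(x)|=|\mc P_N|$. If $b=a+1$, the modules $L_{r,s}$ are unitary, so the $F_k(U)$ are real. The $F_k$ are real and triangular, so all the $u_{-i}$ are real. This proves part (2).
\end{proof}

\section{On the scope of the correspondence}
We close by stating what the above results leave open.

Theorems \ref{thm:verma} and \ref{thm:main} concern the local Hamiltonians. We do not identify the eigenvalues of the $Q$-operators with spectral determinants. The polynomials $F_k$ are produced by the recursion of Proposition \ref{prop:rigid}, and we do not prove that they are linear in the WKB coefficients for $k\geq3$.

We also do not claim that $\mult_{r,s}(U)$ is always $1$. Likewise, the set $\mc M_{a,b}$ allows poles of higher type, and exponents at the origin that lie outside the Kac table. Theorem \ref{thm:main} accounts for such potentials whenever they occur, and the proof of Theorem \ref{thm:alt} shows to which module they belong.

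\end{document}
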